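# Tangent cones of area-minimizing currents, integral or mod $p$, are unique outside a set of codimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an $m$-dimensional area-minimizing current with coefficients in $\mathbb Z$ or $\mathbb Z_p$, in any codimension, has a unique tangent cone outside a set of Hausdorff dimension at most $m-3$. For $m=2$ there are no exceptional points. The same method gives uniqueness outside a set of dimension at most $m-2$ for every stationary integral varifold, and at most $m-8$ for area-minimizing hypersurfaces. The proofs use no multiple-valued functions, center manifolds or frequency functions.

## 1. Results

Let $G$ be $\mathbb Z$ or $\mathbb Z_p$ with $p\ge2$. Let $\Omega\subset\mathbb R^N$ be open, with $N>m$, and let $\Sigma\subset\Omega$ be a properly embedded $C^2$ submanifold. A *minimizer* is an $m$-dimensional rectifiable $G$-chain $T$ in $\Sigma$, without boundary in $\Omega$, that locally minimizes mass in $\Sigma$. For $G=\mathbb Z_p$ these are the currents studied by De Lellis, Hirsch, Marchese and Stuvard [5, 6].

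Write $T_{x,r}$ for the image of $T$ under $q\mapsto(q-x)/r$, and likewise for varifolds. Rates of convergence refer to the mass measures tested against any fixed $C^1_c$ function. For chains they also refer to the flat distance on any fixed ball.

**Theorem A.** *Let $T$ be a minimizer of dimension $m\ge2$. There is a set $E$ with $\dim_{\mathcal H}E\le m-3$, empty if $m=2$, such that $T$ has a unique tangent cone at every $x\in\operatorname{spt}T\setminus E$. For some $\alpha=\alpha(x)>0$, the rescalings $T_{x,r}$ converge at the rate $O(r^\alpha)$ if $G=\mathbb Z$, and $O(|\log r|^{-\alpha})$ if $G=\mathbb Z_p$.*

**Theorem B.** *Let $V$ be an integral $m$-varifold in $\Omega$ with locally bounded generalized mean curvature, for instance a stationary one. Outside a set of Hausdorff dimension at most $m-2$, $V$ has a unique tangent cone, with rate $O(r^{\alpha})$ for some $\alpha=\alpha(x)>0$.*

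**Theorem C.** *An area-minimizing integral $m$-current without boundary in an open subset of $\mathbb R^{m+1}$, $m\ge8$, has a unique tangent cone outside a set of Hausdorff dimension at most $m-8$.*

### Previous results

* **Mod $p$.** The singular set has dimension at most $m-1$ [5, 6]. De Lellis, Minter and Skorobogatova [8] proved uniqueness wherever one tangent cone has an $(m-1)$-dimensional spine. They also proved it at $\mathcal H^{m-2}$-a.e. point where one tangent cone is a plane, or a union of planes meeting in an $(m-2)$-plane. They explicitly left $\mathcal H^{m-2}$-a.e. uniqueness open, because the $(m-2)$-invariant cones mod $p$ are unclassified. Theorem A settles this and gains a further dimension. To my knowledge even the case $m=2$ is new for general $p$. For $p=3$ in $\mathbb R^3$ it is due to Taylor [20].
* **Integral currents.** White [21] proved uniqueness for $m=2$. For $m\ge3$ the best general result was uniqueness $\mathcal H^{m-2}$-almost everywhere, due independently to Krummel and Wickramasekera [13] and to De Lellis, Minter and Skorobogatova [7].
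* **Stationary integral varifolds.** The case $m=1$ is due to Allard and Almgren [2]. In Euclidean space, the recent bound on the singular set in [16] gives an exceptional set of dimension at most $m-1$.
* **Hypersurfaces.** Simon proved uniqueness for $m=7$ [17], and $\mathcal H^{m-7}$-almost everywhere in general [19].

We do not prove uniqueness at every point for $m\ge3$, and our exponent $\alpha$ may depend on the point.

### Method

We prove an inequality (Ł) that bounds the excess of density by the failure of a surface to be conical and invariant in $k$ directions. Section 3 shows that (Ł) forces decay outside a set of dimension $k-1$.

Inequalities of this kind go back to Simon [19], for multiplicity one and under a regularity assumption on the cross-section. Our main task is to obtain (Ł) with any multiplicity and singular cross-sections. We do this by replacing part of $T$ with the cylinder over one of its own slices, and then shortening that slice.

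Several ingredients are adapted from earlier work:

* Allard's strong constancy lemma [1];
* the use of density drops at several centers [15, 19];
* local entropy averages [12];
* averaging over centers, as in the Federer–Fleming deformation theorem;
* White's Fourier analysis of closed curves [21];
* the construction of competitors from paths of descent [10].

We use the following standard results: the slicing, approximation, isoperimetric and compactness theorems for $G$-chains [9, 11]; compactness of minimizers [6, 18]; and Almgren's stratification theorem [22]. The last says that the points at which no tangent cone is invariant along a $k$-plane form a set of dimension at most $k-1$, which is empty if $k=0$.

## 2. Decay implies uniqueness

Throughout, $V$ is an integral $m$-varifold with $|\delta V(X)|\le A\int|X|\,d\|V\|$. The varifold of a minimizer has this property locally [6, 18]. Inside an integral, $v^\perp$ is the component of $v$ normal to $V$ at the point $q$ of integration.

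Put $\Theta(x,r)=\|V\|(B_r(x))/(\omega_mr^m)$. By the monotonicity formula [18, §17], $e^{Ar}\Theta(x,r)$ is nondecreasing, with limit $\Theta(x)$ at $r=0$. Moreover, for $Ar\le1$,
$$
\frac1{\omega_m}\int_{B_r(x)}\frac{|(q-x)^\perp|^2}{|q-x|^{m+2}}\,d\|V\|\le\Theta(x,r)-\Theta(x)+CAr\,\Theta(x,r).\tag{1}
$$
With $r_j=2^{-j}$ and $j$ large, define
$$
d_j(x)=r_j+r_j^{-m-2}\int_{B_{r_j}(x)}|(q-x)^\perp|^2\,d\|V\|,\qquad W_j=\sum_{i\ge j}d_i .
$$
Summing a geometric series and using (1) gives, locally uniformly in $x$,
$$
W_j(x)\le C\big((\Theta(x,r_j)-\Theta(x))_++r_j\big),\qquad d_{j+1}\le2^{m+2}d_j.\tag{2}
$$

Call $x$ *good* if $\sum j^ad_j(x)<\infty$ for some $a>1$. Call it *very good* if $\sum2^{aj}d_j(x)<\infty$ for some $a>0$.

**Lemma 1.** *At a good point the tangent cone is unique, with rate $O(|\log r|^{-\alpha})$ for some $\alpha>0$. At a very good point the rate is $O(r^\alpha)$. For a minimizer the same holds in the flat topology.*

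*Proof.* For $\varphi\in C_c^1(B_\rho)$ let $I(r)=\int\varphi\,d\|V_{x,r}\|$. Testing the first variation with $\varphi((q-x)/r)(q-x)$ gives
$$
|rI'(r)|\le Cr+Cr^{-m-1}\int_{B_{\rho r}(x)}|(q-x)^\perp|\,d\|V\|\le C\sqrt{d_j(x)}
$$
when $r_{j+1}<\rho r\le r_j$.

For a chain, the homotopy $(t,q)\mapsto(q-x)/t$ has Jacobian $t^{-m-2}|(q-x)^\perp|$. So the same bound holds for the flat distance in $B_\rho$ between $T_{x,r}$ and $T_{x,t}$ when $r/2\le t\le r$.

By Cauchy–Schwarz, $\sum_{i\ge j}\sqrt{d_i}$ is $O(j^{(1-a)/2})$ at a good point and $O(2^{-aj/2})$ at a very good point. ∎

## 3. From one inequality to a dimension bound

Fix $R=2^l\ge10m$ with $l$ an integer. For a varifold in $B_R$ with $A\le1$, and orthonormal vectors $e_1,\dots,e_k$ with $0\le k<m$, put
$$
\mathcal E=A+\int_{B_R}\tau^2\,d\|V\|,\qquad\tau^2=|q^\perp|^2+\sum_{i=1}^k|e_i^\perp|^2 .
$$
The inequality we seek is
$$
\Theta(0,R)\le\theta+\varepsilon\quad\Longrightarrow\quad(\Theta(0,1)-\theta)_+^{\kappa}\le C\mathcal E.\tag{Ł}
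$$
When proving (Ł) we may assume that $\mathcal E$ is small, since the hypothesis bounds $\Theta(0,1)$.

**Proposition 2.** *Fix $\theta,\varepsilon,C>0$ and $\kappa\in[1,2)$. Suppose that, locally uniformly in $x$ and for all small $r$, the varifolds $V_{x,r}$ satisfy (Ł) for every orthonormal $k$-frame, with $A=O(r)$. Then the points of density $\theta$ that are not good form a set of dimension at most $k-1$, which is empty if $k=0$. If $\kappa=1$, the same holds with "very good".*

*Proof.* Suppose not. The exceptional set is Borel. If $k\ge1$, a countable decomposition and Frostman's lemma [14] give $s>k-1$, a large index $j_0$, and a probability measure $\mu$ on a compact set $F$ of exceptional points, such that
$$
\mu(B_r(z))\le Cr^s\ \text{ for all }z,r,\qquad\Theta(x,r_j)\le\theta+\varepsilon\ \text{ for }x\in F,\ j\ge j_0.
$$
If $k=0$, let $\mu$ be the Dirac mass at an exceptional point.

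Let $\mathcal Q_j$ be nested dyadic grids of cubes of diameter $r_{j+1}$, and let $Q_j(x)\in\mathcal Q_j$ contain $x$. We ignore cubes of measure zero.

*Step 1: broad cubes occur at a positive fraction of scales.* Fix an integer $\lambda\ge1$ and $\eta\in(0,1)$, chosen below. Call $Q\in\mathcal Q_j$ *broad* if the $r_{j+\lambda}$-neighborhood of every affine $(k-1)$-plane contains at most a fraction $1-\eta$ of $\mu(Q)$. If $k=0$, call every cube broad.

Let $\chi_j(x)$ be $1$ if $Q_j(x)$ is broad and $0$ otherwise. Put $n_j=\chi_{j_0}+\dots+\chi_j$. We claim that
$$
\liminf_{j\to\infty}n_j(x)/j>0\quad\text{for }\mu\text{-a.e. }x.\tag{3}
$$

Assume $k\ge1$ and fix $s'\in(k-1,s)$. Let $h(Q)\le\lambda N$ be the base-2 entropy of the normalized distribution of $\mu$ among the descendants of $Q$ in $\mathcal Q_{j+\lambda}$. At most $C_N2^{\lambda(k-1)}$ descendants meet a neighborhood as above. So if $Q$ is not broad,
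$$
h(Q)\le1+\log_2C_N+\lambda(k-1)+\eta\lambda N\le\lambda s',
$$
provided $\lambda$ is large and $\eta$ is small.

The functions
$$
\log_2\frac{\mu(Q_{i\lambda}(x))}{\mu(Q_{(i+1)\lambda}(x))}-h(Q_{i\lambda}(x))
$$
are martingale differences with uniformly bounded second moments. By the strong law of large numbers and the Frostman bound,
$$
\liminf_{n\to\infty}\frac1n\sum_{i<n}h(Q_{i\lambda}(x))\ge\lambda s\quad\text{a.e.}
$$
Thus the indices $i$ with $Q_{i\lambda}(x)$ broad have lower density at least $(s-s')/N$. This proves (3).

*Step 2: the estimate in a broad cube.* Let $\bar d_j(x)$ be the $\mu$-average of $d_j$ over $Q_j(x)$. We claim that on $F$, for $j\ge j_0$,
$$
\chi_jW_j^\kappa\le C_1(d_j+\bar d_j).\tag{4}
$$

Suppose $Q_j(x)$ is broad. The points of $F\cap Q_j(x)$ where $d_j\le2\bar d_j(x)/\eta$ carry a fraction at least $1-\eta/2$ of its measure. We can therefore choose such points $x_1,\dots,x_k$ successively, each at distance at least $r_{j+\lambda}$ from the affine span of $x$ and its predecessors.

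Gram–Schmidt gives orthonormal $e_1,\dots,e_k$ that are linear combinations of the vectors $(x_i-x)/r_j$ with bounded coefficients. We have
$$
(x_i-x)^\perp=(q-x)^\perp-(q-x_i)^\perp,\qquad B_{r_{j+1}}(x)\subset B_{r_j}(x_i).
$$
Hence the varifold $V_{x,r_{j+l+1}}$ has $\mathcal E\le C(d_j(x)+\bar d_j(x))$. By (Ł) and (2), the same bound holds for $W_{j+l+1}(x)^\kappa$. Since $W_j\le W_{j+l+1}+Cd_j$ and $d_j$ is bounded, (4) follows.

*Step 3: a weighted sum.* Fix $\delta\in(0,1)$ with $4C_1\delta\le1$. We choose an increasing $f>0$ and a summable sequence $c_n\ge0$ such that
$$
(f(n)-f(n-1))\,t\le\delta f(n)t^\kappa+c_n\qquad(t\ge0,\ n\ge1).
$$

* If $\kappa=1$, take $f(n)=(1-\delta)^{-n}$ and $c_n=0$.
* If $\kappa>1$, take $f(n)=(n+1)^a$ with $1<a<1/(\kappa-1)$. Young's inequality gives $c_n=C(n+1)^{a-\kappa/(\kappa-1)}$.

Put
$$
I_J=\int\sum_{j\ge j_0}f(n_{\min(j,J)})\,d_j\,d\mu<\infty .
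$$
Summation by parts and (4) give
$$
\begin{aligned}
I_J&=\int\Big(f(0)W_{j_0}+\sum_{j=j_0}^J\big(f(n_j)-f(n_j-\chi_j)\big)W_j\Big)d\mu\\
&\le C+\delta C_1\sum_{j=j_0}^J\int f(n_j)(d_j+\bar d_j)\,d\mu .
\end{aligned}
$$
The function $n_j$ is constant on each cube of $\mathcal Q_j$, so $\bar d_j$ can be replaced by $d_j$ in the last integral. Hence $I_J\le C+I_J/2$.

Letting $J\to\infty$ gives $\sum f(n_j)d_j<\infty$ almost everywhere. By (3), $\mu$-a.e. point is good, and very good if $\kappa=1$. This contradicts the choice of $F$. ∎

## 4. Slices, and the proof of Theorem B

Write $q=(y,z)\in\mathbb R^k\times\mathbb R^{N-k}$, where $e_1,\dots,e_k$ span the first factor. Put $n=m-k$ and $\sigma=\mathcal H^{n-1}(S^{n-1})$. Define $\pi(y,z)=(y,|z|)$, and let $r(b)$ denote the last coordinate of $b\in\mathbb R^{k+1}$. Set
$$
U=(-1,1)^k\times(1,3),\qquad U'=(-\tfrac12,\tfrac12)^k\times(\tfrac32,\tfrac52).
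$$
For a.e. $b\in U$, let $\ell(b)$ be the $(n-1)$-dimensional mass of the slice of $V$ in the sphere $\pi^{-1}(b)$, divided by $r(b)^{n-1}$.

The gradients of the components of $\pi$ are orthonormal. On $\pi^{-1}(U)$ their normal parts are $O(\tau)$. So the tangential Jacobian satisfies
$$
0\le1-J\pi\le1-(J\pi)^2\le C\tau^2.\tag{5}
$$

**Lemma 3.** *Suppose $\Theta(0,R)\le\Lambda$. There is a number $\bar\theta$ such that, with $C=C(N,\Lambda)$:*

1. *$\Theta(0,1)-C\mathcal E\le\bar\theta\le\Theta(0,R)+C\mathcal E$;*
2. *$\big|\int(r^{1-n}g)\circ\pi\,d\|V\|-\sigma\bar\theta\int g\big|\le C\|g\|_{C^1}\mathcal E$ for all $g\in C_c^\infty(U)$;*
3. *$|\{b\in U':|\ell(b)-\sigma\bar\theta|>t\mathcal E\}|\le C/t$ for all $t>0$.*

*Proof.* Put $s=|z|^2$, and consider vector fields $X=(Y(y,s),h(y,s)z)$ with compact support in $B_R$. We have
$$
e_i^\top\cdot e_j=\delta_{ij}-e_i^\perp\cdot e_j^\perp,\qquad z^\top\cdot e_i=-z^\perp\cdot e_i^\perp,\qquad z^\top\cdot z=s-|z^\perp|^2,
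$$
and $\operatorname{div}_Vz=n+\sum|e_i^\perp|^2$. All the error terms are $O(\tau^2)$, so the first variation gives
$$
\Big|\int(\operatorname{div}_yY+nh+2s\,\partial_sh)\,d\|V\|\Big|\le C\|(Y,h)\|_{C^1}\mathcal E.\tag{6}
$$

Let $f(y,s)$ be smooth and supported in $\{|y_i|\le3,\ s\le9\}$, with $\int_{\mathbb R^k\times\mathbb R^n}f(y,|z|^2)=0$. Put $\bar f(s)=\int f\,dy$ and fix a bump function $\zeta(y)$ of integral one supported in $(-1,1)^k$. The function
$$
h=\zeta(y)\int_0^1\bar f(t^2s)\,t^{n-1}dt
$$
vanishes for $s\ge9$ and solves $nh+2s\partial_sh=\zeta\bar f$. Integrating one variable at a time, we solve $\operatorname{div}_yY=f-\zeta\bar f$ with support in the same box and $\|Y\|_{C^1}\le C\|f\|_{C^1}$. If $k=0$, take $\zeta=1$ and omit $Y$. Then (6) gives
$$
\Big|\int f\,d\|V\|\Big|\le C\|f\|_{C^1}\mathcal E.\tag{7}
$$

Let $\phi(|q|^2)$ be smooth, radially nonincreasing, constant on $B_1$ and supported in $B_2$, with integral one over $\mathbb R^m$. Put $\bar\theta=\int\phi\,d\|V\|$. This is an average of $\Theta(0,t)$ over $1\le t\le2$, so monotonicity gives assertion 1. Assertion 2 is (7) for $f=r^{1-n}g-(\sigma\int g)\phi$.

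Let $u=\ell-\sigma\bar\theta$. By the coarea formula, (5) and assertion 2,
$$
\Big|\int ug\Big|\le C\|g\|_{C^1}\mathcal E\qquad(g\in C_c^\infty(U)).\tag{8}
$$
Given $\xi\in C_c^\infty(U;\mathbb R^{k+1})$, apply (6) with $Y=r^{1-n}(\xi_1,\dots,\xi_k)$ and $h=r^{-n}\xi_{k+1}$. Together with (5), this gives
$$
\Big|\int u\operatorname{div}\xi\Big|\le C\|D\xi\|_\infty\mathcal E.
$$
By Hahn–Banach, $\partial_iu=\sum_j\partial_jF_{ij}$ in $U$, for measures $F_{ij}$ of total variation at most $C\mathcal E$.

Let $K$ be the gradient of the fundamental solution of $\Delta$ in $\mathbb R^{k+1}$, multiplied by a cutoff supported in $B_{1/4}$ and equal to one near $0$. Then $\operatorname{div}K=\delta_0-g_0$ with $g_0\in C_c^\infty(B_{1/4})$. After mollifying $u$ and $F$, we have on $U'$
$$
u=g_0*u+\sum_{i,j}\partial_jK_i*F_{ij}.
$$
The first term is $O(\mathcal E)$ by (8). The second satisfies the Calderón–Zygmund weak $(1,1)$ estimate. Removing the mollification gives assertion 3. ∎

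**Proof of Theorem B.** Take $k=m-1$. Then $\sigma=2$, and $\ell(b)$ is an integer because it counts points with multiplicity. By Lemma 3 there is an integer $\ell$ with $|\ell/2-\bar\theta|\le C\mathcal E$.

Let $\theta\in\frac12\mathbb N$ and suppose $\Theta(0,R)\le\theta+\frac14$. For small $\mathcal E$ we get $\ell/2<\theta+\frac12$, and hence $\ell/2\le\theta$. So $\Theta(0,1)\le\theta+C\mathcal E$, which is (Ł) with $\kappa=1$.

By stratification, outside a set of dimension at most $m-2$ some tangent cone is invariant along an $(m-1)$-plane. Such a cone has $\mathcal E=0$, so its density lies in $\frac12\mathbb N$. Apply Proposition 2 to each of these countably many densities, and then Lemma 1. ∎

## 5. Shortening one-dimensional cycles

Let $S$ be a unit sphere of dimension at least two. A *path* from a $1$-cycle $\gamma$ to a $1$-cycle $\gamma'$ is a rectifiable $2$-chain $X$ in $[0,3]\times S$ with $\partial X=\{3\}\times\gamma'-\{0\}\times\gamma$. All three have coefficients in $G$. Write $X_t$ for the slices by the first coordinate, and define
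$$
\operatorname{cost}(X)=\int|\partial_t^\perp|^2\,d\|X\|+\int_0^3\big(\mathbf M(X_t)-\mathbf M(\gamma)\big)_+dt .
$$

**Proposition 4.** *Given $L_0>0$ and $B\ge1$, there are $\varepsilon_0,c>0$ and $\kappa\in[1,2)$, with $\kappa=1$ if $G=\mathbb Z$, such that the following holds. Every $1$-cycle $\gamma$ with $e:=\mathbf M(\gamma)-L_0\in(0,\varepsilon_0]$ admits a path $X$ to some $\gamma'$ with*
$$
\mathbf M(\gamma)-\mathbf M(\gamma')-B\operatorname{cost}(X)\ge c\,e^\kappa .
$$

A cycle mod $p$ can have arbitrarily many junctions. We first reduce to networks of bounded complexity.

### 5.1. A penalized problem

Let $\operatorname{Fill}$ denote the least mass of a $G$-chain in $S$ with a given boundary. By the isoperimetric inequality, it is continuous under flat convergence of cycles. Take $0<\beta\le\varepsilon_0\le1$ and put
$$
K=2B,\qquad M_0=\mathbf M(\gamma)+\beta,\qquad\Lambda=L_0+2 .
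$$
No constant below depends on $\gamma$ or $\beta$.

Polyhedral approximation, followed by radial projection, gives an integral current $\Gamma_0$ in $S$ such that
$$
\partial\Gamma_0=pZ_0,\qquad\mathbf M(\Gamma_0)+K\operatorname{Fill}(\Gamma_0-\gamma)\le M_0,
$$
where $Z_0$ is an integral $0$-chain. If $G=\mathbb Z$, read $\partial\Gamma_0=0$ and $Z_0=0$. Masses of integral currents are taken over $\mathbb Z$.

By Federer–Fleming compactness, we can choose $\Gamma$ minimizing
$$
\mathbf M(\Gamma)+K\operatorname{Fill}(\Gamma-\gamma)
$$
among integral currents in $S$ with $\partial\Gamma=pZ$, where $Z$ is integral and $\mathbf M(Z)\le\mathbf M(Z_0)$.

A *cable* of weight $w$ from $x$ to $x'$ is an integral $1$-current $P$ with two properties:

* $\|P\|$ is the sum of the length measures of $w$ curves joining $x$ to $x'$;
* $\partial P=w([x']-[x])$ as a $G$-chain.

**Lemma 5.** *For every small $\delta>0$, the current $\Gamma$ is a sum, with additive mass, of at most $C(\delta,K,\Lambda,G,S)$ cables of mass at most $\delta$ and weight $1$ or $p/2$. If $G=\mathbb Z$, the cables come from cutting closed curves into arcs with lengths in $[\delta/2,\delta]$.*

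*Proof.* By [11, 4.2.25], $\Gamma$ is a sum of oriented simple curves, with additive mass and additive boundary mass. Call the closed curves *loops*, the others *edges*, and the points of $\operatorname{spt}Z$ *vertices*. Exactly $p|Z(x)|$ edges end at a vertex $x$.

Varying one curve with velocity $v$ for time $t$ changes the filling term by at most $K|t|\int|v|+o(t)$. So each curve, parametrized by arclength, has Euclidean curvature at most $K_1=K+1$. Moving a vertex together with its edges shows that the unit tangents leaving it sum to zero. We call this *balancing*.

Thus $\Gamma$ is a $1$-varifold with mean curvature at most $K_1$, and each loop has length at least $1/K_1$. This proves the lemma for $G=\mathbb Z$. From now on let $G=\mathbb Z_p$.

*Step 1: a Euclidean competitor.* Let $b$ be an integral $0$-chain on a Euclidean unit sphere, with total multiplicity $pj$ and $\mathbf M(b)>p$. We claim that there is an integral $1$-current $P$ in the closed ball with
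$$
\partial P=b+pZ',\qquad\mathbf M(P)\le\mathbf M(b)-\eta_0,
$$
where $\eta_0=\eta_0(p)>0$. Moreover, $\mathbf M(Z')\le|j|$ if $j\ne0$, and $\mathbf M(Z')\le2$ if $j=0$.

List $b$ as $\mathbf M(b)$ signed unit vectors, and start with the radii joining them to $0$. There are three cases.

* Two vectors $v,v'$ of opposite signs satisfy $|v+v'|\ge1/(8p)$. Replace their radii by the chord.
* Both signs occur, but there is no such pair. Then at least $w=\lfloor p/2\rfloor+1$ vectors of a majority sign lie within $1/(8p)$ of one unit vector $v$. Reroute $w$ of them along $[0,v]$, adding length at most $1/8$. Then change the multiplicity $w$ on $[0,v]$ to $w-p$, saving at least $1$. Here $\mathbf M(Z')=\big||j|-1\big|+1$.
* All signs agree, so $\mathbf M(b)\ge2p$. Some $p$ of the vectors have a sum of norm at least $1/4$. Otherwise, exchanging one vector shows that any two differ by less than $1/2$, and then every such sum has norm at least $1$. Move the common endpoint of these $p$ radii a distance $1/(4p)$ in the direction of their sum.

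In each case the saving is bounded below in terms of $p$.

*Step 2: a density bound.* We claim that for each $\eta>0$ there is $\rho_1\in(0,\eta]$, independent of $Z_0$, such that
$$
\|\Gamma\|(B_t(z))\le(p+\eta)t\quad\text{if }t\le3\rho_1\text{ and }z\text{ is within }\rho_1\text{ of a vertex.}\tag{9}
$$

For a vertex $x$, put $u(\rho)=\|\Gamma\|(B_\rho(x))/\rho$. This is bounded by monotonicity. For a.e. $\rho$, the slice $b_\rho$ of $\Gamma$ in $\partial B_\rho(x)$ satisfies $\mathbf M(b_\rho)\le u+\rho u'$.

Replace $\Gamma$ inside the ball by the competitor of Step 1, or by the radii if $\mathbf M(b_\rho)\le p$, and project to $S$. This does not increase $\mathbf M(Z)$. Indeed, $Z$ has mass at least $|j|$ in the ball, and at least $2$ if $j=0$, because $x$ is a vertex. The cone construction bounds the change in the filling term. So minimality gives
$$
u(\rho)\le\mathbf M(b_\rho)-\eta_0\mathbf 1_{\{\mathbf M(b_\rho)>p\}}+C\rho\,(1+\mathbf M(b_\rho)).
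$$

Fix a small $\rho_2$. The function $u$ is bounded and the singular part of its derivative is nonnegative. Hence some such $\rho\in[e^{-C/\eta_0}\rho_2,\rho_2]$ satisfies $\rho u'\le\eta_0/2$. At this radius the last inequality forces $\mathbf M(b_\rho)\le p$ and $u(\rho)\le p+C\rho_2$. Monotonicity about $z$ now gives (9), once $\rho_2$ and then $\rho_1$ are small.

In particular, every vertex has exactly $p$ edges.

*Step 3: short edges come in bundles.* Below, $o(1)$ denotes a quantity that tends to zero with $\eta$. Call an edge *short* if its endpoints are at distance $d\le\rho_1$ and its length is at most $2d$. By the curvature bound, every edge of length at most $\rho_1$ is short, and tangents vary by $o(1)$ along arcs of length $2\rho_1$.

We claim that if a short edge joins $x$ to $x'$, then $p$ is even and exactly $p/2$ short edges join them. We call these edges a *bundle*. Balancing shows that there are at most $p/2$ of them.

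For the converse we use induction over the finitely many distances $d=|x-x'|$. Put $v=(x'-x)/d$. We first show that $p$ is even and that $p/2$ edges at $x$ have length at least $d$ and initial direction $v+o(1)$.

* Suppose all edges at $x$ have length at least $d$. The density at $x'$ is $p/2$, so (1) and (9) give
$$
\int_{B_{3d}(x')}|(q-x')^\perp|^2\,d\|\Gamma\|=o(1)\,d^3.
$$
Therefore each edge leaves $x$ in the direction $\pm v+o(1)$. By balancing, exactly half have each sign.
* Suppose some edge at $x$ has length less than $d$. By induction it lies in a bundle, and this bundle does not contain the given edge. By balancing, the other $p/2$ edges at $x$ have a common direction up to $o(1)$, and this direction is $v$. None of them has length less than $d$. Otherwise they would form a second bundle, containing the given edge, whose endpoints are closer than $d$.

The same statement holds at $x'$, with $-v$ in place of $v$.

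Take the initial arcs of length $d$ of these edges. Each has length $(1-o(1))d$ inside the ball with diameter $[x,x']$. By (9), that ball has mass at most $(p+\eta)d/2$. So each of the $p/2$ arcs from $x'$ overlaps one of the arcs from $x$, as subarcs of the same edge. That edge joins $x$ to $x'$ and has length at most $2d$. This proves the claim.

*Step 4: counting.* Each vertex lies in at most two bundles, so the bundles form open or closed chains.

An end of an open chain meets an edge that is not short, and there are at most $\Lambda/\rho_1$ such edges. A closed chain contains every edge at each of its vertices. It therefore has mean curvature at most $K_1$, and mass bounded below by monotonicity. So the number of chains, loops and non-short edges is bounded.

We may assume $p\rho_1\le\delta/2$. Cut each chain at vertices into pieces of mass at most $\delta$, all but one of mass at least $\delta/2$. Since $p/2\equiv-p/2\pmod p$, each piece is a cable of weight $p/2$. Cut the loops and the remaining edges into arcs in the same way. ∎

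### 5.2. Proof of Proposition 4

List the endpoints of the cables as $\mathbf x\in S^\nu$. If $G=\mathbb Z$, list all subdivision points separately, even if some coincide in $S$. Let cable $i$ have weight $w_i$ and run from $x_{a(i)}$ to $x_{b(i)}$. Define
$$
L(\mathbf y)=\sum_iw_i\operatorname{dist}_S(y_{a(i)},y_{b(i)}),\qquad\mathbf y\in S^\nu .
$$
By Lemma 5, only finitely many functions $L$ can occur. For $\mathbf y$ near $\mathbf x$, the corresponding weighted geodesic arcs form a $G$-cycle $\gamma(\mathbf y)$ of mass at most $L(\mathbf y)$.

Let $\mathbf y$ minimize $L(\mathbf y)+K'|\mathbf y-\mathbf x|^2$ on $S^\nu$, where $K'$ is large and chosen after $\delta$. Put $\gamma'=\gamma(\mathbf y)$ and
$$
g_1=M_0-\mathbf M(\Gamma),\qquad g_2=\mathbf M(\Gamma)-L(\mathbf x),\qquad g_3=L(\mathbf x)-L(\mathbf y).
$$
These numbers are nonnegative, and $K'|\mathbf y-\mathbf x|^2\le g_3\le\Lambda$. In particular we may assume $|\mathbf y-\mathbf x|\le\delta/100$.

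**The path.** We build $X$ from three pieces of duration one. The $i$-th piece will contribute at most $\beta+g_i/(2B)$ to the cost.

We use the following estimate. Let $f_0,f_1$ be Lipschitz curves in $S$ with $|f_0-f_1|\le D\le1$, and let $f_t$ be the normalization of $(1-t)f_0+tf_1$. Then
$$
|\partial_tf_t|\le2D,\qquad\operatorname{Len}f_t\le(1+D^2)\big((1-t)\operatorname{Len}f_0+t\operatorname{Len}f_1\big).\tag{10}
$$
On the surface swept out by $(t,f_t)$, it follows that
$$
\int|\partial_t^\perp|^2\le\iint|\partial_tf_t|^2|f_t'|\le CD^2(\operatorname{Len}f_0+\operatorname{Len}f_1).\tag{11}
$$

*First piece.* Stay at $\gamma$, jump to $\Gamma$ at time $1/2$ through a least-mass filling, and then stay at $\Gamma$. The cost is at most $\beta+g_1/K$.

*Second piece.* Let $P$ be a cable from $x$ to $x'$, and put $E_P=\mathbf M(P)-w\operatorname{dist}_S(x,x')$. Every point $q$ of $P$ satisfies
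$$
\operatorname{dist}_S(x,q)+\operatorname{dist}_S(q,x')-\operatorname{dist}_S(x,x')\le E_P .
$$
By the spherical Pythagorean theorem, $q$ lies within $D=C\sqrt{\delta E_P}$ of the geodesic arc from $x$ to $x'$.

Let $\Pi$ be the nearest point projection onto the convex cone spanned by $x$ and $x'$, followed by normalization. It fixes $x$ and $x'$ and moves points of $P$ by at most $D$. It stretches curves in $P$ by a factor at most $1+CD^2$. By the constancy theorem, $\Pi_\#P$ is the geodesic arc with weight $w$, as a $G$-chain.

Apply (10) and (11) to the curves of $P$ and their images under $\Pi$. Summing over the cables gives a path from $\Gamma$ to $\gamma(\mathbf x)$ of cost at most
$$
\beta+C\delta^2\sum_PE_P=\beta+C\delta^2g_2.
$$
Choose $\delta$ so that $C\delta^2\le1/(2B)$.

*Third piece.* Apply (10) and (11) to the constant-speed arcs of $\gamma(\mathbf x)$ and $\gamma(\mathbf y)$, with $D=C|\mathbf y-\mathbf x|$. The lateral boundaries cancel in $G$. The cost is at most $\beta+C\Lambda g_3/K'$. Choose $K'\ge2BC\Lambda$.

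With $g=g_1+g_2+g_3=M_0-L(\mathbf y)$, we have shown that
$$
\mathbf M(\gamma)-\mathbf M(\gamma')-B\operatorname{cost}(X)\ge g/2-(1+3B)\beta .
$$
Since $\beta$ can be arbitrarily small, it remains to prove $g\ge ce^\kappa$.

**The gain.** If $L(\mathbf y)\le L_0+e/2$, then $g\ge e/2$ and we are done. So assume
$$
e/2<L(\mathbf y)-L_0\le2\varepsilon_0.
$$
The vector $v=2K'(\mathbf x-\mathbf y)$ is a Fréchet subgradient at $\mathbf y$ of $L$, extended by $+\infty$ off $S^\nu$. Also $|v|^2\le4K'g$. It therefore suffices to show
$$
(L(\mathbf y)-L_0)^\kappa\le C|v|^2.\tag{12}
$$

We use the nonsmooth Łojasiewicz inequality of Bolte, Daniilidis and Lewis [3, Theorem 3.1]. Let $f$ be subanalytic, with closed domain on which it is continuous. Then near each critical point $a$ there is $\vartheta<1$ such that $|f-f(a)|^\vartheta\le C|v|$ for all limiting subgradients $v$.

This applies to $L$. Near noncritical points the subgradients are bounded away from zero. By compactness of $S^\nu$, (12) holds with some $\kappa\in[1,2)$ when $\varepsilon_0$ is small.

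**The exponent for $G=\mathbb Z$.** Here $\gamma(\mathbf y)$ consists of boundedly many closed geodesic polygons, with sides in $[\delta/4,2\delta]$. The function $L$ is smooth near $\mathbf y$. Its gradient consists, up to sign, of the jumps $J_i$ of the unit tangents. Thus $J:=\sum|J_i|\le C|v|$.

Let $f$ be one of the polygons, of length $\ell$, parametrized by arclength. Then $f''+f=\sum J_i\delta_{t_i}$, where the sum runs over its vertices. Write $f=\sum_n f_ne^{\mathrm i\lambda_nt}$ with $\lambda_n=2\pi n/\ell$. Then
$$
|1-\lambda_n^2|\,|f_n|\le CJ.
$$
Let $n_*$ be a positive integer nearest to $\ell/2\pi$. For $|n|\ne n_*$ we have $|1-\lambda_n^2|\ge c(1+n^2)$, and so
$$
\sum_{|n|\ne n_*}\big(1+|1-\lambda_n^2|\big)|f_n|^2\le CJ^2 .
$$
Since $|f|=|f'|=1$, Parseval's identity gives $\sum|f_n|^2=1$ and $\sum(1-\lambda_n^2)|f_n|^2=0$. Hence
$$
|1-\lambda_{n_*}^2|\,(1-CJ^2)\le CJ^2.
$$
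So $\operatorname{dist}(\ell,2\pi\mathbb Z)\le CJ^2$ when $J$ is small, and this bound is trivial otherwise.

Summing over the polygons gives $\operatorname{dist}(L(\mathbf y),2\pi\mathbb Z)\le C|v|^2$. If $\varepsilon_0$ is small in terms of $L_0$, the left side is at least $L(\mathbf y)-L_0$. This is (12) with $\kappa=1$. ∎

## 6. Proof of Theorem A

**Proposition 6.** *For every $\theta>0$ there are $\varepsilon,C>0$ and $\kappa\in[1,2)$, with $\kappa=1$ if $G=\mathbb Z$, such that the following holds. Let $T$ be a rectifiable $G$-chain of dimension $m$ without boundary in $B_R$, whose varifold has mean curvature at most $A\le1$. Suppose that*
$$
\|T\|(B_R)\le\|T+Y\|(B_R)+A\tag{13}
$$
*for every $m$-cycle $Y$ with compact support in $B_R$. Then (Ł) holds with $k=m-2$.*

*Proof.* We use the notation of Section 4, with $n=2$ and $\sigma=2\pi$. Let $S$ be the unit sphere of $\mathbb R^{N-k}$. Identify $\pi^{-1}(U)$ with $U\times S$, with the metric $db^2+r(b)^2g_S$. For a.e. $a\in U$, the slice of $T$ by $\pi$ is $\{a\}\times\gamma_a$, where $\gamma_a$ is a $1$-cycle in $S$ of mass $\ell(a)$. Below, $D_\rho$ denotes a ball in $\mathbb R^{m-1}$.

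*Step 1: freezing a slice.* Fix $\chi\in C_c^\infty(D_{1/4};[0,1])$ with $\chi=1$ on $D_{1/8}$. For $(w,\omega,h)\in U\times S\times D_{1/2}$, define
$$
\Phi(w,\omega,h)=(a,b,\omega),\qquad a=w+(1-\chi(h))h,\quad b=w-\chi(h)h .
$$
This is a diffeomorphism onto its image, with inverse $h=a-b$, $w=b+\chi(h)h$. It is a composition of shears, so $da\,db=dw\,dh$. Its image contains $\{a\in U',\ |b-a|<1/2\}\times S$.

For a.e. $a\in U'$, let $T_a$ be the slice at $a$ of $\Phi_\#(T\times[D_{1/2}])$. It is an $m$-chain without boundary in $D_{1/2}(a)\times S$. Where $\chi=0$ we have $w=b$, and where $\chi=1$ we have $w=a$. So, with suitable orientations,
$$
T_a=T\ \text{ on }\{|b-a|>\tfrac14\},\qquad T_a=[D_{1/8}(a)]\times\gamma_a\ \text{ on }\{|b-a|<\tfrac18\}.
$$
Replacing $T$ by $T_a$ in $D_{1/2}(a)\times S$ is therefore admissible in (13). The change of mass satisfies
$$
\Delta(a):=\mathbf M(T_a)-\|T\|(D_{1/2}(a)\times S)\ge-A.
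$$

*Step 2: freezing costs $O(\mathcal E)$ on average.* Fix $0\le\psi\in C_c^\infty(U')$ with integral one. By the area and coarea formulas,
$$
\int\psi(a)\mathbf M(T_a)\,da=\int_{D_{1/2}}\int\psi(a)\,|\mathcal L\vec T|\,d\|T\|(w,\omega)\,dh .
$$
On the right, $a=a(w,h)$. The linear map $\mathcal L$ sends an $m$-vector $\xi$ to the contraction of $\Phi_*(\xi\wedge\partial_{h_1}\wedge\dots\wedge\partial_{h_{m-1}})$ with $da_1\wedge\dots\wedge da_{m-1}$.

Write $\vec T=\sum_{j\ge1}\xi_j$, where $\xi_j$ has $j$ factors tangent to $S$ and $m-j$ factors tangent to $U$. There is no term with $j=0$, because $\dim U=m-1$. We have $|\xi_1|=J\pi$, so (5) gives $\sum_{j\ge2}|\xi_j|^2\le C\tau^2$.

The map $\mathcal L$ is bounded and preserves the number of factors tangent to $S$. So the vectors $\mathcal L\xi_j$ are mutually orthogonal. Since $da\,db=dw\,dh$, we also have $|\mathcal L\xi_1|=|\xi_1|\,r(b)/r(w)$. Therefore
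$$
|\mathcal L\vec T|\le\frac{r(b)}{r(w)}+C\tau^2 .
$$
It follows that $\int\psi\Delta\le\int(g/r)\circ\pi\,d\|T\|+C\mathcal E$, where
$$
g(w)=\int_{D_{1/2}}\Big[\psi\big(w+(1-\chi(h))h\big)\,r\big(w-\chi(h)h\big)-\psi(w+h)\,r(w)\Big]dh .
$$
This is a fixed function in $C_c^\infty(U)$. Its integral vanishes, because both terms integrate to $\iint\psi(a)\,r(a-h)\,da\,dh$. So Lemma 3(2) gives $\int\psi\Delta\le C\mathcal E$.

Apply Chebyshev's inequality to $\Delta+A\ge0$, and use Lemma 3(3). We obtain a point $a\in U'$ with
$$
\Delta(a)\le C\mathcal E,\qquad|\ell(a)-2\pi\bar\theta|\le C\mathcal E.\tag{14}
$$

*Step 3: inserting a path.* Let $X$ be a path from $\gamma_a$ to a cycle $\gamma'$ with $\mathbf M(\gamma')\le\mathbf M(\gamma_a)$. Put $\rho(t)=(6-t)/60$ and define
$$
\Xi(v,t,\omega)=(a+\rho(t)v,\ \omega)\quad\text{on }S^{m-2}\times[0,3]\times S .
$$
In $T_a$, replace $[D_{1/10}(a)]\times\gamma_a$ by
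$$
\pm\,\Xi_\#([S^{m-2}]\times X)+[D_{1/20}(a)]\times\gamma',
$$
with the sign chosen so that the boundary is unchanged.

Let $u=|\partial_t^\top|$ on $X$. The Jacobian of $\Xi$ on $S^{m-2}\times X$ is
$$
\rho^{m-2}\,r\sqrt{(u/60)^2+r^2(1-u^2)}\le\rho^{m-2}\,r\,u/60+C|\partial_t^\perp|^2 .
$$
By the coarea formula, the first term on the right integrates to $\int r(b)\mathbf M(X_{t(b)})\,db$ over the annulus, where $\rho(t(b))=|b-a|$. So the replacement changes the mass by at most
$$
-c_1\big(\mathbf M(\gamma_a)-\mathbf M(\gamma')-B\operatorname{cost}(X)\big),
$$
where $c_1>0$ and $B\ge1$ depend only on $m$. By (13) and (14),
$$
\mathbf M(\gamma_a)-\mathbf M(\gamma')-B\operatorname{cost}(X)\le C\mathcal E.\tag{15}
$$

Take $\varepsilon_0$ and $\kappa$ from Proposition 4, for this $B$ and $L_0=2\pi\theta$. Put $\varepsilon=\varepsilon_0/4\pi$. If $\Theta(0,R)\le\theta+\varepsilon$ and $\mathcal E$ is small, then (14) and Lemma 3(1) give $\ell(a)\le L_0+\varepsilon_0$. Proposition 4 and (15) then yield
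$$
(\ell(a)-2\pi\theta)_+^\kappa\le C\mathcal E .
$$
Since $\Theta(0,1)\le\ell(a)/2\pi+C\mathcal E$, this proves (Ł). ∎

**Proof of Theorem A.** For $x\in\operatorname{spt}T$ and small $r$, the nearest point projection onto the rescaled $\Sigma$ is $(1+Cr)$-Lipschitz on $B_R$. Projecting competitors shows that $T_{x,r}$ satisfies the hypotheses of Proposition 6 with $A=O(r)$, locally uniformly in $x$. So Proposition 2 applies with $k=m-2$ to every density $\theta$.

Let $\mathcal D$ be the set of densities of nonzero minimizing $G$-cones in $\mathbb R^N$ whose varifolds are invariant along an $(m-2)$-plane. Such cones have $\mathcal E=0$. By Proposition 6, for each $\theta\in\mathcal D$ the interval $(\theta,\theta+\varepsilon(\theta)]$ contains no element of $\mathcal D$. Hence $\mathcal D$ is countable.

Tangent cones of $T$ at $x$ minimize in $T_x\Sigma$, and therefore in $\mathbb R^N$. By stratification, $\Theta(x)\in\mathcal D$ outside a set of dimension at most $m-3$, which is empty if $m=2$.

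Let $E$ be the union of this set with the exceptional sets of Proposition 2 for $\theta\in\mathcal D$. Lemma 1 completes the proof. ∎

## 7. Proof of Theorem C

Locally the current is a finite sum of minimizing boundaries [18, §§27, 37]. So it suffices to treat one such boundary. Take $k=m-7$ and $A=0$. We claim that for each $\theta>0$, (Ł) holds for all minimizing boundaries in $B_R$, with some $\varepsilon$, $C$ and $\kappa\in[1,2)$.

Suppose not. Then, after rotations, there are minimizing boundaries $T_j$ with
$$
\Theta_j(0,R)\le\theta+1/j,\qquad(\Theta_j(0,1)-\theta)_+^{2-1/j}>j\,\mathcal E_j.\tag{16}
$$
A subsequence converges to a minimizing boundary with $\mathcal E=0$. This limit is a cone $\mathbb R^k\times\mathbf C$ of density $\theta$, where $\mathbf C\subset\mathbb R^8$ is minimizing. By the regularity theory [18, §37], $\mathbf C$ has a smooth link of multiplicity one, whose area is $\sigma\theta$.

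By Allard's theorem the convergence is smooth near the closure of $\pi^{-1}(U)$. So the normalized slices $\gamma_a\subset S^7$ of $T_j$ converge smoothly to the link, uniformly for $a\in U'$.

Let $\nu$ and $\mathrm{II}$ be the unit normal and second fundamental form of $T_j$. The functions $q\cdot\nu$ and $e_i\cdot\nu$ solve the Jacobi equation. By interior estimates, they are $O(\mathcal E_j^{1/2})$ in $C^1$ on $\pi^{-1}(U')$. Up to sign, their gradients are $\mathrm{II}(q^\top,\cdot)$ and $\mathrm{II}(e_i^\top,\cdot)$.

The vectors $q^\top,e_1^\top,\dots,e_k^\top$ are uniformly independent, and they span the normal space of the slice within $T_j$. Since $\operatorname{tr}\mathrm{II}=0$, the trace of $\mathrm{II}$ along the slice is $O(\mathcal E_j^{1/2})$. The same bound holds for $z\cdot\nu$. Hence the mean curvature $H$ of $\gamma_a$ in $S^7$ is $O(\mathcal E_j^{1/2})$.

We now apply the Łojasiewicz–Simon inequality for area near the smooth minimal link [17, Theorem 3]. It gives $\kappa\in[1,2)$, independent of $j$, such that
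$$
|\ell(a)-\sigma\theta|^\kappa\le C\|H\|_{L^2}^2\le C\mathcal E_j .
$$
By Lemma 3, $(\Theta_j(0,1)-\theta)_+^\kappa\le C\mathcal E_j$. This contradicts (16) for large $j$, and proves the claim.

As in Section 6, the claim implies that the $(m-7)$-invariant minimizing boundary cones have countably many densities. Stratification, Proposition 2 and Lemma 1 complete the proof. ∎
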